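\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}{\partial_t}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Large solutions for the Vlasov--Maxwell--Fokker--Planck system]
{Global diffusion limit for the three-dimensional Vlasov--Maxwell--Fokker--Planck system with large data}
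\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Vlasov--Maxwell--Fokker--Planck system; global classical solutions; large data; diffusion limit}
\subjclass[2020]{35Q83, 35Q84, 35Q61, 35B25}

\begin{abstract}
The existence of large global classical solutions is a long-standing question for the three-dimensional Vlasov--Maxwell--Fokker--Planck system. We answer it in the strongly collisional regime: data of arbitrary size generate a unique global solution once the relaxation time $\eps$ is below a threshold that depends only on a norm of the data. The result covers the classical and relativistic models, one or two species, and both finite mass and a uniform background. We also justify the drift--diffusion limit for these ill-prepared data, uniformly in time and, after an initial layer, at the optimal rate $\mathcal O(\eps)$. The electromagnetic waves keep an amplitude of order one and oscillate at frequency $1/\eps$. We eliminate them from Darcy's law by an effective density built from the canonical momentum. The large-data bounds of the limiting system can then be transferred to the kinetic one.
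\end{abstract}
\maketitle

\section{Introduction}

In a weakly ionized gas or a semiconductor, charged particles collide mainly with a surrounding medium, and they interact with each other through the electromagnetic field that they create. When the collisions are modeled by friction and diffusion in momentum, one obtains the \emph{Vlasov--Maxwell--Fokker--Planck system}
\begin{equation}\label{VMFP}
\left\{
\begin{aligned}
&\pt f_i+v_i\cdot\nabla_xf_i+z_i(E+v_i\times B)\cdot\nabla_pf_i
=\frac1\eps\dive_p\big(D_i(\nabla_pf_i+v_if_i)\big),\\
&\pt E-\curl B=-\sum_iz_i\int v_if_i\,dp,\qquad \pt B+\curl E=0,\\
&\dive E=\sum_iz_i(\rho_i-n_i),\qquad \dive B=0,\qquad \rho_i=\int f_i\,dp,
\end{aligned}\right.
\end{equation}
with initial data $(f_{i,0},E_0,B_0)$. Here $x,p\in\R^3$, the function $f_i(t,x,p)\ge0$ is the distribution of the species $i\in\{1,\dots,N\}$ of charge $z_i\neq0$, and $\eps\in(0,1]$ is the relaxation time. The velocity is $v_i=\nabla_pU_i$. With arbitrary constants $m_i,\nu_i>0$, the kinetic energy $U_i$ and the diffusion matrix $D_i$ are either
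\begin{align}
&U_i=\frac{|p|^2}{2m_i},&&D_i=\nu_i\mathrm I &&\text{(classical), or}\label{class}\\
&U_i=\sqrt{m_i^2+|p|^2},&&D_i=\nu_i\mathrm I\quad\text{or}\quad D_i=\nu_i\frac{m_i^2\mathrm I+p\otimes p}{U_i}&&\text{(relativistic).}\label{rel}
\end{align}
The two relativistic operators are those of \cite{BG} and \cite{AC,PM}, respectively. The constants $n_i$ are the densities at infinity. Either they all vanish (\emph{finite mass}, $\sigma:=0$), or they are all positive (\emph{uniform background}, $\sigma:=1$). We assume that
\begin{equation}\label{Z}
N\le2,\quad\text{or all the }z_i\text{ have the same sign}.
\end{equation}

Two groups of earlier results are relevant here.

\medskip\noindent\textbf{Well-posedness.}
If Maxwell's equations are replaced by the Poisson equation, large smooth solutions of the classical model are global in three dimensions, by a theorem of Bouchut \cite{Bou}. For the collisionless Vlasov--Maxwell system, DiPerna and Lions \cite{DL} constructed weak solutions. The recent preprint \cite{OAI} obtains large classical solutions of the collisionless relativistic one-species system for compactly supported distributions. The Fokker--Planck operator destroys compact support in $p$ instantly.

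For the Vlasov--Maxwell--Fokker--Planck system, large classical solutions were obtained in the reduced geometry $x\in\R$, $p\in\R^2$, by Pankavich and Schaeffer \cite{PS} in the classical case and by Pankavich and Michalowski \cite{PM} in the relativistic case. As explained in \cite{PS}, the field bounds there come from a conservation law particular to that geometry. In three dimensions, Yang and Yu \cite{YY} and Chae \cite{Chae} proved global existence for small perturbations of a Maxwellian.

\medskip\noindent\textbf{Diffusion limit.}
Let $M_i=e^{-U_i}/\int e^{-U_i}dp$. For functions of $p$ attached to the species $i$, put
\[
\av{\psi}=\int\psi M_i\,dp,\qquad a(\psi,\psi')=\av{D_i\nabla_p\psi\cdot\nabla_p\psi'}.
\]
The slow variables $(f^\eps,E^\eps,B^\eps)(t)=(f,E,B)(t/\eps)$ satisfy the constraints in \eqref{VMFP} and
\begin{equation}\label{scaled}
\left\{
\begin{aligned}
&\eps\pt f_i^\eps+v_i\cdot\nabla_xf^\eps_i+z_i(E^\eps+v_i\times B^\eps)\cdot\nabla_pf^\eps_i
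=\frac1\eps\dive_p\Big(M_iD_i\nabla_p\frac{f_i^\eps}{M_i}\Big),\\
&\eps\pt E^\eps-\curl B^\eps=-\eps\sum_iz_ij_i^\eps,\qquad \eps\pt B^\eps+\curl E^\eps=0,
\qquad j_i^\eps=\frac1\eps\int v_if_i^\eps\,dp.
\end{aligned}\right.
\end{equation}
As $\eps\to0$, one expects $f_i^\eps\to\rho_i^*M_i$, with a flux given by Darcy's law $j_i^*=-\kappa_i(\nabla\rho_i^*+z_i\rho_i^*\nabla\phi^*)$. This leads to the \emph{drift--diffusion system}
\begin{equation}\label{DD}
\pt\rho_i^*=\kappa_i\dive(\nabla\rho_i^*+z_i\rho_i^*\nabla\phi^*),\qquad
-\Delta\phi^*=\sum_iz_i(\rho_i^*-n_i),\qquad \rho_i^*(0)=\rho_{i,0}.
\end{equation}
The constant $\kappa_i>0$ is defined in \eqref{cell}. It equals $1/\nu_i$ when $D_i=\nu_i\mathrm I$.

For the Poisson coupling, this limit was proved by compactness in \cite{PoS,Gou,EM}, and strong convergence results were obtained in \cite{HR,Zh,Bl,FQ}. Fang and Qi \cite{FQ} mention the Maxwell coupling as a possible extension of their small-data theory. For that coupling, Bostan and Goudon \cite{BG} treated the reduced geometry, and El Ghani \cite{EG} studied the limit of weak solutions.

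\medskip\noindent\textbf{Our contributions.}
We know of no earlier result on the following question. \emph{Does the three-dimensional system \eqref{scaled} have global classical solutions for large data, and do they converge to \eqref{DD} at a rate that is uniform in time?} We answer both parts affirmatively for small $\eps$.

Our starting point is the work of Peng, Shou and Xu \cite{PSX} on the damped Euler--Poisson system. They solve the limiting equation for large data by a maximum principle. Then they pass its bounds to the relaxation system through an error estimate for an effective unknown suggested by Darcy's law. This strategy goes back to Peng \cite{Peng}, and it was also developed by Choi and Jung \cite{CJ}.

Let $\cH=L^2(M_i\,dp)$, and let $\cV\subset\cH$ be the space with norm $|\psi|_\cV^2=\av{\psi^2}+a(\psi,\psi)$. We write $H^k(\cH)=H^k(\R^3_x;\cH)$, and so on. A symbol without the index $i$ inside a norm stands for the whole family. Set
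\[
h_i^\eps=\frac{f_i^\eps}{M_i}-n_i,\qquad
\omega(t)=\begin{cases}(1+t)^{5/4},&\sigma=0,\\ 1,&\sigma=1.\end{cases}
\]
Given any $L>0$, we consider data, possibly depending on $\eps$, such that
\begin{equation}\label{data}
\begin{gathered}
f_{i,0}\ge0,\qquad \dive E_0=\sum_iz_i(\rho_{i,0}-n_i),\qquad \dive B_0=0,\\
\|h_0\|_{H^2(\cH)}+\|(E_0,B_0)\|_{H^2}+(1-\sigma)\|\rho_0\|_{L^1}\le L.
\end{gathered}
\end{equation}

\begin{theorem}\label{thm1}
Assume \eqref{Z} and let $L>0$. There are $\eps_0,K>0$, depending only on $L$ and the constants $z_i,m_i,\nu_i,n_i$, with the following property. For $0<\eps\le\eps_0$ and all data satisfying \eqref{data}, system \eqref{scaled} has a unique global solution with
\begin{equation}\label{space}
h^\eps\in C(\R_+;H^2(\cH))\cap L^2_{\rm loc}(\R_+;H^2(\cV)),\qquad (E^\eps,B^\eps)\in C(\R_+;H^2).
\end{equation}
It satisfies $f_i^\eps\ge0$ and
\begin{equation}\label{bound}
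\begin{aligned}
&\sup_{t\ge0}\Big(\omega\|h^\eps\|_{H^2(\cH)}^2+\|(E^\eps,B^\eps)\|_{H^2}^2\Big)\\
&\qquad+\int_0^\infty\omega\Big(\frac1{\eps^2}\|h^\eps-\av{h^\eps}\|_{H^2(\cV)}^2+\|\nabla\rho^\eps\|_{H^1}^2\Big)dt\le K^2.
\end{aligned}
\end{equation}
If in addition $f_0\in C^\infty$, $h_0\in H^k(\cH)$ and $(E_0,B_0)\in H^k$ for every $k$, then the solution is classical: it is $C^1$ in $t$ and $C^\infty$ in the other variables.
\end{theorem}

\begin{remark}
We describe the scope of Theorem \ref{thm1}.
\begin{itemize}
\item For $\sigma=0$ it applies to every $0\le f_0\in C_c^\infty(\R^6)$ with compatible fields in $H^2$. For $\sigma=1$ it allows arbitrarily large perturbations of the Maxwellian, including regions of vacuum. No symmetry is required, and $\eps_0$ does not depend on higher norms.
\item For $\sigma=0$, the change of unknowns $\eps^2f(\eps t,\eps x,p)$, $\eps(E,B)(\eps t,\eps x)$ turns \eqref{VMFP} into the system with relaxation time $1$. That system therefore has global classical solutions of arbitrarily large mass and energy.
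\item Global regularity for \emph{all} data at a \emph{fixed} $\eps$ is not proved here. Condition \eqref{Z} is used only to solve \eqref{DD}.
\end{itemize}
\end{remark}

The second theorem describes the limit. Let $-\nabla\phi^\eps$ be the gradient part of $E^\eps$. Let $(E^\circ,B^\circ)$ solve the linear Maxwell system with Ohm's law
\begin{equation}\label{Ohm}
\eps\pt E^\circ-\curl B^\circ=-\eps\sum_i\kappa_iz_i(z_i\rho_i^*E^\circ-\nabla\rho_i^*),\qquad
\eps\pt B^\circ+\curl E^\circ=0,
\end{equation}
with data $(E_0,B_0)$.

\begin{theorem}\label{thm2}
In the setting of Theorem \ref{thm1}, let $\rho^*$ be the solution of \eqref{DD} given by Theorem \ref{thmDD}. There are $C,c>0$, depending only on $L$ and the constants of the model, such that for all $t\ge0$
\begin{gather}
\|(\rho^\eps-\rho^*)(t)\|_{L^2}+\|\nabla(\phi^\eps-\phi^*)(t)\|_{L^6}
+\|\nabla(\rho^\eps-\rho^*)\|_{L^2(\R_+;L^2)}\le C\eps,\label{err1}\\
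\|f^\eps(t)/M-\rho^*(t)\|_{L^2(\cH)}\le C\big(\eps+e^{-ct/\eps^2}\big),\label{err2}\\
\|(E^\eps-E^\circ,B^\eps-B^\circ)(t)\|_{L^2}\le C\eps\sqrt{1+t}.\label{err3}
\end{gather}
If $\rho_0$ is independent of $\eps$ and $\rho^*(t_1)\ne\rho^*(t_2)$ for some $0<t_1<t_2$, then the rate in \eqref{err2} is optimal:
\begin{equation}\label{sharp}
\liminf_{\eps\to0}\ \eps^{-1}\sup_{t_1\le t\le t_2}\|f^\eps(t)/M-\rho^*(t)\|_{L^2(\cH)}>0.
\end{equation}
\end{theorem}

\begin{remark}
The data are ill-prepared in two ways.
\begin{itemize}
\item The distribution $f_0$ need not be close to a local Maxwellian. This produces the initial layer in \eqref{err2}.
\item The transverse field $E_T=E^\eps+\nabla\phi^\eps$ and the magnetic field need not be small. By \eqref{bound} and Maxwell's equations, $\|(E_T,B^\eps)\|_{L^2}$ changes by at most $C\sqrt t$ on $[0,t]$. So the solution is in general not close in energy norm to an electrostatic one.
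\end{itemize}
\end{remark}

The proof has three ingredients. The first is a hypocoercive estimate which is linear in the energy, apart from one coefficient. It bounds the left-hand side of \eqref{bound} on $[0,T]$ by
\[
CL^2\exp\Big(C\int_0^T\omega\|\nabla\rho^\eps\|_{H^1}^2\,dt\Big)
\]
(Lemma \ref{L:gron}). Thus the quantity to be borrowed from the limiting system is a dissipation integral, whereas in \cite{PSX} it is a pointwise bound on the density.

The second ingredient is the comparison of $\rho^\eps$ with $\rho^*$. Darcy's law for \eqref{scaled} contains the drift $\rho_i^\eps E_T$, which is of order one and has no counterpart in \eqref{DD}. In the Coulomb gauge, however, $E_T=-\eps\pt A$. When $D_i=\nu_i\mathrm I$, we use the effective density
\[
\rho_i^\eps-\frac{\eps}{\nu_i}\dive\int(p+z_iA)f_i^\eps\,dp .
\]
It solves the drift--diffusion equation up to $\mathcal O(\eps)$ (Lemma \ref{L:eff}). With $A=0$, this is the kinetic form of the corrected density in \cite{CJ}. The canonical momentum $p+z_iA$ is used for moment bounds in \cite{PS}, and the removal of oscillating terms by a small corrector is classical in fast singular limits \cite{Sch}. We need neither decay nor dispersion of the waves.

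The third ingredient deals with a loss of derivatives. The error estimate controls $\nabla(\rho^\eps-\rho^*)$ in $L^2$, and we need it in $H^1$. We therefore regularize the hypocoercive cross term at the scale $\eps$, in the manner of Dolbeault, Mouhot and Schmeiser \cite{DMS}. This gains one derivative on $\rho^\eps$ at frequencies below $1/\eps$, which is enough to interpolate (Lemma \ref{L:transfer}).

At the fluid level, a related limit from the Euler--Maxwell system was justified globally in time, at the rate $\eps$ and for small data, by Crin-Barat, Peng, Shou and Xu \cite{CPSX}.

Section \ref{s2} contains the functional inequalities, and Section \ref{s3} solves \eqref{DD}. The kinetic energy estimate is derived in Section \ref{s4} and the error estimates in Section \ref{s5}. Sections \ref{s6} and \ref{s7} complete the proofs of the two theorems.

\section{Preliminaries}\label{s2}

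The letters $C,c$ denote positive constants that depend only on the model. Dependence on $L$ is shown by a subscript. No constant depends on $\eps$ or on time. We omit the index $i$ in formulas that concern a single species. The Fourier transform in $x$ is denoted by a hat, and the $H^k$ norms are defined by the multiplier $(1+|\xi|^2)^{k/2}$. We put $\theta_i=1/n_i$ if $\sigma=1$ and $\theta_i=1$ if $\sigma=0$, so that $\theta_in_i=\sigma$.

\begin{lemma}\label{L:mom}
For $\psi,\psi'\in\cV$ and $b\in\R^3$,
\begin{gather}
|\psi-\av\psi|_\cV^2\le Ca(\psi,\psi),\qquad |v\psi|_\cH\le C|\psi|_\cV,\label{poinc}\\
\av{(1+|v|)|\psi||\nabla_p\psi'|}\le C|\psi|_\cV|\psi'|_\cV,\label{force}\\
\av{\nabla_p\psi}=\av{v\psi},\qquad \av{(v\times b)\cdot\nabla_p\psi}=0.\label{cancel}
\end{gather}
\end{lemma}

\begin{proof}
Since $|D|\le C(1+|p|)$, truncation and mollification show that $C_c^\infty$ is dense in $\cV$. In the three models \eqref{class}--\eqref{rel}, $Dv$ equals $\nu p/m$, $\nu v$ and $\nu p$, respectively. Put $\mu=1+Dv\cdot v$. In each case there is a ball $\mathcal B$ such that
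\[
|v|^2\le C\mu,\qquad (1+|v|^2)\,\mathrm I\le C\mu D,\qquad
\tfrac12Dv\cdot v-\dive_p(Dv)\ge c\mu-C\mathbf 1_{\mathcal B}.
\]
As $\nabla_pM=-vM$, integration by parts gives
\[
\av{(Dv\cdot v-\dive_p(Dv))\psi^2}=2\av{\psi Dv\cdot\nabla_p\psi}\le\tfrac12\av{Dv\cdot v\,\psi^2}+2a(\psi,\psi).
\]
Hence $\av{\mu\psi^2}\le Ca(\psi,\psi)+C\int_{\mathcal B}\psi^2dp\le C|\psi|_\cV^2$. This proves the second bound in \eqref{poinc} and, by Cauchy--Schwarz, \eqref{force}. For the first bound in \eqref{poinc}, apply the same inequality to $\psi$ minus its mean over $\mathcal B$, and use Poincar\'e's inequality on $\mathcal B$. Finally, \eqref{cancel} follows from $\nabla_pM=-vM$ and $\dive_p(Mv\times b)=0$.
\end{proof}

Since $\av v=0$, the Lax--Milgram lemma gives a unique $\chi=(\chi_1,\chi_2,\chi_3)\in\cV^3$ with $\av\chi=0$ that solves the first equation in
\begin{equation}\label{cell}
a(\chi_k,\psi)=\av{v_k\psi}\quad(\psi\in\cV),\qquad \av{v_k\chi_l}=a(\chi_k,\chi_l)=\kappa\delta_{kl}.
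\end{equation}
The second relation holds by rotation invariance, and it defines $\kappa>0$. If $D=\nu\mathrm I$, then $\chi=p/\nu$ and $\kappa=1/\nu$.

We shall use some standard inequalities in $\R^3_x$. Let $y,y'\in L^6$ have gradients in $H^1$, and let $w\in H^2$ take values in a Hilbert space. By Leibniz' rule and the embeddings $W^{1,6}\subset L^\infty$ and $H^1\subset L^4$,
\begin{equation}\label{prod}
\begin{gathered}
\|y\|_{L^\infty}\le C\|\nabla y\|_{H^1},\qquad \|yw\|_{H^2}\le C\|\nabla y\|_{H^1}\|w\|_{H^2},\\
\|\nabla(yy')\|_{H^1}\le C\|\nabla y\|_{H^1}\|\nabla y'\|_{H^1}.
\end{gathered}
\end{equation}
If $\nabla\phi=\nabla(-\Delta)^{-1}q$, then
\begin{equation}\label{ell}
\|\nabla\phi\|_{L^6}\le C\|q\|_{L^2},\qquad \|\nabla\phi\|_{L^\infty}+\|\nabla^2\phi\|_{H^1}\le C\|q\|_{H^1}.
\end{equation}
Nash's inequality reads
\begin{equation}\label{nash}
\|y\|_{L^2}^2\le C\|y\|_{L^1}^{4/5}\|\nabla y\|_{L^2}^{6/5}.
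\end{equation}

\begin{lemma}\label{L:ode}
Let $\cE,\cD,S\ge0$, with $\cE$ absolutely continuous and $\cE'+c\cD\le S$. If $\sigma=0$, assume also that $\cE\le C(\cD+L^{4/5}\cD^{3/5})$. Then
\[
\omega(t)\cE(t)+\int_0^t\omega\cD\,d\tau\le C\Big(\cE(0)+L^2+\int_0^t\omega S\,d\tau\Big).
\]
\end{lemma}

\begin{proof}
For $\sigma=1$, integrate. For $\sigma=0$, let $\omega_0=(t_0+t)^{5/4}$. If $t_0\ge1$ is a large constant, Young's inequality gives
$\omega_0'\cE\le\frac c2\omega_0\cD+CL^2(t_0+t)^{-5/4}$.
Integrate $(\omega_0\cE)'$ and use $\omega\le\omega_0\le C\omega$.
\end{proof}

\section{Large global solutions of the drift--diffusion system}\label{s3}

The large-data theory of \eqref{DD} under \eqref{Z} rests on known sign properties; see \cite{BHN,CIL} and, for the maximum principle with one species, \cite{PSX}. We prove the precise bounds that we need. Write $u_i^*=\rho_i^*-n_i$, $q^*=\sum_iz_iu_i^*$ and $E^*=-\nabla\phi^*$.

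\begin{theorem}\label{thmDD}
Assume \eqref{Z} and \eqref{data}. Then \eqref{DD} has a unique global solution with $u^*\in C(\R_+;H^2)\cap L^2_{\rm loc}(\R_+;H^3)$. It is nonnegative, and
\begin{equation}\label{DDbound}
\sup_{t\ge0}\big(\omega\|u^*\|_{H^2}^2+(1-\sigma)\|\rho^*\|_{L^1}\big)
+\int_0^\infty\big(\omega\|\nabla u^*\|_{H^2}^2+\|q^*\|_{H^1}^2\big)dt\le C^*_L.
\end{equation}
\end{theorem}

We drop the stars in this section. The system reads
\begin{equation}\label{DDu}
\pt u_i-\kappa_i\Delta u_i+\kappa_iz_in_iq=-\kappa_iz_i\dive(u_iE),\qquad \dive E=q.
\end{equation}
By \eqref{prod} and \eqref{ell}, $\|uE\|_{H^2}\le C\|q\|_{H^1}\|u\|_{H^2}$. The contraction principle therefore gives a unique local solution in $C([0,T];H^2)\cap L^2(0,T;H^3)$, which continues as long as its $H^2$ norm is bounded. Moreover $E\in C([0,T];L^2)$. Indeed, $E(0)$ is the gradient part of $E_0$, and $\pt q+(\sum_i\kappa_iz_i^2n_i)q$ is the divergence of a field in $L^2(0,T;L^2)$.

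\begin{lemma}[Maximum principle]\label{L:max}
We have $0\le\rho_i\le C_L$. If $\sigma=0$, then $\|\rho_i(t)\|_{L^1}\le\|\rho_{i,0}\|_{L^1}$.
\end{lemma}

\begin{proof}
The negative part $y$ of $\rho_i$ satisfies $\frac d{dt}\|y\|_{L^2}^2\le-\kappa_iz_i\int qy^2dx$, so it vanishes.

Let $\lambda=\max_k|z_k|\|u_{k,0}\|_{L^\infty}+\sum_k|z_k|n_k$, $\ell_i=n_i+\lambda/|z_i|$ and $y_i=(\rho_i-\ell_i)_+$. Then $y_i(0)=0$, and
\[
\frac1{2\kappa_i}\frac d{dt}\|y_i\|_{L^2}^2+\|\nabla y_i\|_{L^2}^2
=z_i\int\rho_iE\cdot\nabla y_i\,dx=-z_i\int q\Big(\frac{y_i^2}2+\ell_iy_i\Big)dx.
\]
Consider a point where $y_i>0$, so that $|z_i|u_i>\lambda$. If all charges have the same sign, then $\operatorname{sgn}(z_i)q\ge\lambda-\sum_k|z_k|n_k\ge0$. If there are two species $i,k$ of opposite signs, then $\operatorname{sgn}(z_i)q=|z_i|u_i-|z_k|u_k\ge-|z_k|y_k$. In both cases the right-hand side is at most $C(\ell_i+\|y\|_{L^\infty})\|y\|_{L^2}^2$. Summing over $i$ and using Gr\"onwall's lemma, we get $y=0$.

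For $R\ge1$ let $\zeta_R=\exp(-\sqrt{1+|x|^2}/R)$. If $\sigma=0$, then
$\frac d{dt}\int\rho_i\zeta_R\,dx\le CR^{-1}(1+\|E\|_{L^\infty})\int\rho_i\zeta_R\,dx$. Integrate and let $R\to\infty$.
\end{proof}

\begin{lemma}[Dissipation of the charge]\label{L:charge}
We have $\int_0^T\|q\|_{H^1}^2dt\le C_L$.
\end{lemma}

\begin{proof}
Let $\sigma=0$. Testing with $|z_i|\rho_i/\kappa_i$ gives
\[
\frac12\frac d{dt}\sum_i\frac{|z_i|}{\kappa_i}\|\rho_i\|_{L^2}^2+\sum_i|z_i|\|\nabla\rho_i\|_{L^2}^2
=-\frac12\int q\sum_iz_i|z_i|\rho_i^2\,dx\le0 .
\]
The sign is clear if all charges have the same sign. For two opposite charges, the last sum equals $q(|z_1|\rho_1+|z_2|\rho_2)$. By \eqref{nash} and Lemma \ref{L:ode}, $\omega\|\rho\|_{L^2}^2+\int_0^t\omega\|\nabla\rho\|_{L^2}^2d\tau\le CL^2$. The claim follows, since $1/\omega$ is integrable.

Let $\sigma=1$. For $\eta>0$, the function $G_i(s)=(s+\eta)\log\frac{s+\eta}{n_i+\eta}-(s-n_i)$ satisfies $0\le G_i(s)\le(s-n_i)^2/n_i$ for $s\ge0$. Testing with $G_i'(\rho_i)/\kappa_i$, we find
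\[
\sum_i\int_0^T\!\!\int\frac{|\nabla\rho_i|^2}{\rho_i+\eta}\,dx\,dt\le CL^2+\sum_iz_i\int_0^T\!\!\int\frac{\rho_i}{\rho_i+\eta}E\cdot\nabla\rho_i\,dx\,dt.
\]
We have $E\cdot\nabla\rho_i\in L^1$, and $\nabla\rho_i=0$ almost everywhere on $\{\rho_i=0\}$. As $\eta\to0$, the last sum thus tends to $\iint E\cdot\nabla q=-\iint q^2$. Since $\rho_i\le C_L$, we obtain $\int_0^T(\|\nabla\rho\|_{L^2}^2+\|q\|_{L^2}^2)dt\le C_L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmDD}]
Take the $H^2$ inner product of \eqref{DDu} with $\theta_iu_i/\kappa_i$ and sum over $i$. The linear coupling contributes $\sigma\|q\|_{H^2}^2\ge0$, so
\[
\frac d{dt}\sum_i\frac{\theta_i}{\kappa_i}\|u_i\|_{H^2}^2+c\|\nabla u\|_{H^2}^2\le C\|q\|_{H^1}^2\|u\|_{H^2}^2.
\]
Lemma \ref{L:ode} applies, by \eqref{nash} and Lemma \ref{L:max}. Gr\"onwall's lemma and Lemma \ref{L:charge} then give \eqref{DDbound} on the interval of existence. That interval is therefore $\R_+$.
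\end{proof}

\section{A priori estimates for the Vlasov--Maxwell--Fokker--Planck system}\label{s4}

From now on we omit the superscript $\eps$ and write $F(t)=\|(E,B)(t)\|_{H^2}$. The kinetic equation in \eqref{scaled} means that, for all $\psi\in\cV$,
\begin{equation}\label{weak}
\begin{gathered}
\pt\av{h\psi}+\frac1\eps\dive\av{vh\psi}+\frac1{\eps^2}a(h,\psi)=\frac1\eps\mathcal S(\psi),\\
\mathcal S(\psi)=z\av{(n+h)(E+v\times B)\cdot\nabla_p\psi}.
\end{gathered}
\end{equation}
We denote by $c_0>0$ a constant that depends only on the model. It is taken small enough for the finitely many absorptions below.

\subsection{Local solutions}

\begin{lemma}\label{L:loc}
Let $h_0\in H^2(\cH)$ and $\eps F(0)\le c_0$. There is a unique solution in the class \eqref{space} on an interval $[0,T]$, where $T>0$ depends only on $\eps$ and an upper bound for $\|h_0\|_{H^2(\cH)}$. If the data have $k\ge2$ derivatives in $x$ in these spaces, then \eqref{space} holds on $[0,T]$ with $H^k$ in place of $H^2$.
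\end{lemma}

\begin{proof}
Let $T\le\eps^2$, and equip $\mathcal X=C([0,T];H^2(\cH))\cap L^2(0,T;H^2(\cV))$ with the norm
\[
\|h\|_{\mathcal X}=\sup_{[0,T]}\|h\|_{H^2(\cH)}+\eps^{-1}\|h\|_{L^2(0,T;H^2(\cV))}.
\]
First regard $\mathcal S\in L^2(0,T;H^2(\cV'))$ as given. For each $\xi$, the form $\eps^{-2}a(\hat h,\bar\psi)+\mathrm i\eps^{-1}\av{v\cdot\xi\,\hat h\bar\psi}$ is bounded on $\cV$ by \eqref{poinc}. Its real part at $\psi=\hat h$ is $\eps^{-2}(|\hat h|_\cV^2-|\hat h|_\cH^2)$. Lions' theorem \cite[Chapter 3]{LM} gives a unique solution for each $\xi$, and
\[
\pt|\hat h|_\cH^2+\eps^{-2}|\hat h|_\cV^2\le2\eps^{-2}|\hat h|_\cH^2+|\hat{\mathcal S}|_{\cV'}^2.
\]
Hence $\|h\|_{\mathcal X}\le C_0(\|h_0\|_{H^2(\cH)}+\|\mathcal S\|_{L^2(0,T;H^2(\cV'))})$, with an absolute constant $C_0\ge1$.

Fix $\varrho\ge2C_0\|h_0\|_{H^2(\cH)}+1$. Given $h$ with $\|h\|_{\mathcal X}\le\varrho$, solve Maxwell's equations with $j_i=\eps^{-1}\av{v_ih_i}$. This gives $F\le F_1:=F(0)+CT\varrho/\eps$. Then solve the linear problem with $\mathcal S$ as in \eqref{weak}, and call the solution $\Phi(h)$. By \eqref{force} and \eqref{prod},
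\[
\|\Phi(h)\|_{\mathcal X}\le\varrho/2+CF_1(T^{1/2}+\eps\varrho),\qquad
\|\Phi'(h)\|\le C\eps F_1+CT\eps^{-1}(T^{1/2}+\eps\varrho).
\]
For small $c_0$ and then small $T$, the map $\Phi$ preserves the ball and $\|\Phi'\|\le1/2$. Its fixed point is a solution. Any other solution lies in the ball on a short time interval, which gives uniqueness. The divergence constraints propagate by the continuity equation.

For higher regularity we use the parameter trick of \cite{Ang}. The map $\Phi$ is a continuous polynomial in $h$ and the data. By the implicit function theorem, the solution depends smoothly on the data. For data with $k$ derivatives, translation in $x$ defines a $C^{k-2}$ map from $\R^3$ into the data space. The system commutes with translations, so the same holds for the solution.
\end{proof}

In the rest of this section the data satisfy \eqref{data}, the solution is defined on some $[0,T]$, and
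\begin{equation}\label{small}
\eps F(t)\le c_0\quad\text{on }[0,T].
\end{equation}

\begin{lemma}\label{L:pos}
We have $f_i\ge0$. If $\sigma=0$, then $\|\rho_i(t)\|_{L^1}\le\|\rho_{i,0}\|_{L^1}$.
\end{lemma}

\begin{proof}
Let $y$ be the negative part of $n+h$. Then $y\le|h|$ and $y\in L^2(0,T;L^2(\cV))$, while $\pt h\in L^2(0,T;L^2(\cV'))$. Test \eqref{weak} with $-y$ and integrate in $x$. The transport term vanishes, and \eqref{force} gives
\[
\frac12\frac d{dt}\|y\|_{L^2(\cH)}^2+\frac1{\eps^2}\int a(y,y)\,dx\le\frac{CF}\eps\|y\|_{L^2(\cV)}^2\le\frac1{\eps^2}\|y\|_{L^2(\cV)}^2.
\]
Hence $y=0$ by Gr\"onwall's lemma.

If $\sigma=0$, then $h\ge0$. From $|v|\le R^{1/2}+R^{-1}|v|^3$ we get $|\av{vh}|\le R^{1/2}\rho+CR^{-1}|h|_\cH$. Let $\zeta_R$ be as in Lemma \ref{L:max}, so that $|\nabla\zeta_R|\le\zeta_R/R$ and $\|\zeta_R\|_{L^2}\le CR^{3/2}$. Then
\[
\frac d{dt}\int\rho\zeta_R\,dx=\frac1\eps\int\av{vh}\cdot\nabla\zeta_R\,dx
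\le\frac C{\eps R^{1/2}}\Big(\int\rho\zeta_R\,dx+\|h\|_{L^2(\cH)}\Big).
\]
Integrate and let $R\to\infty$.
\end{proof}

\subsection{Darcy's law with remainder}
Decompose
\[
h=u+\eps g,\qquad u=\av h=\rho-n,\qquad \av g=0.
\]
Then $j=\av{vg}$, and $\dive E=q:=\sum_iz_iu_i$. By \eqref{cancel},
\[
\mathcal S(\psi)=znE\cdot\av{v\psi}+\cN(\psi),\qquad
\cN(\psi)=zuE\cdot\av{v\psi}+\eps z\av{g(E+v\times B)\cdot\nabla_p\psi}.
\]
In particular the magnetic field acts only on $g$. We have $\cN(1)=0$ and, by \eqref{force} and \eqref{prod},
\begin{equation}\label{Nbound}
\|\cN\|_{H^2(\cV')}\le CF\big(\|\nabla u\|_{H^1}+\eps\|g\|_{H^2(\cV)}\big).
\end{equation}
Put $w=\av{h\chi}=\eps\av{g\chi}$ and $\Pi_{kl}=\av{\chi_kv_lg}$. By \eqref{poinc}, $|\Pi|\le C|g|_\cH$. Taking $\psi=1$ and $\psi=\chi_k$ in \eqref{weak}, and using \eqref{cell}, we obtain
\begin{equation}\label{moments}
\pt u+\dive j=0,\qquad \eps\pt w+\kappa\nabla u+\eps\dive\Pi+j=\kappa znE+\cN(\chi).
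\end{equation}
The second equation can be written as
\begin{equation}\label{darcy}
j=-\kappa\nabla\rho+\kappa z\rho E-\eps\pt w-\eps r,\qquad
r_k=(\dive\Pi)_k-z\av{g(E+v\times B)\cdot\nabla_p\chi_k},
\end{equation}
where
\begin{equation}\label{rbound}
\|r\|_{L^2}\le C(1+F)\|g\|_{H^2(\cV)}.
\end{equation}

\subsection{Energy and dissipation estimates}
Let $\Lambda_\eps$ be the Fourier multiplier with symbol $|\xi|(1+\eps^2|\xi|^2)^{-1/2}$, and set
\[
\cD=\|g\|_{H^2(\cV)}^2+\|\Lambda_\eps u\|_{H^2}^2,\qquad
Y(t)=\omega(t)\|h(t)\|_{H^2(\cH)}^2+F(t)^2+\int_0^t\omega\cD\,d\tau .
\]
Since $\eps\le1$, we have $\|\nabla u\|_{H^1}\le\|\Lambda_\eps u\|_{H^2}$.

\begin{lemma}\label{L:energy}
There is a functional $\cE$, equivalent to $\|h\|_{H^2(\cH)}^2+\sigma F^2$ uniformly in $\eps$, such that
\begin{equation}\label{energy}
\cE'+c\cD\le CF^2\|\nabla u\|_{H^1}^2.
\end{equation}
\end{lemma}

\begin{proof}
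We work at a fixed frequency $\xi$. Test the Fourier transform of \eqref{weak} with the conjugate of $\theta_i\hat h_i$, take the real part and sum over $i$. The linear force terms add up to $\sigma\re(\hat E\cdot\sum_iz_i\overline{\hat j_i})$, and Maxwell's equations show that this equals $-\frac\sigma2\pt|(\hat E,\hat B)|^2$. With \eqref{poinc} and $\cN(1)=0$, we get
\begin{equation}\label{e1}
\pt\Big(\sum_i\theta_i|\hat h_i|_\cH^2+\sigma|(\hat E,\hat B)|^2\Big)+c|\hat g|_\cV^2\le C|\hat\cN|_{\cV'}^2.
\end{equation}

Let $b=(1+\eps^2|\xi|^2)^{-1}$ and
\[
I=\eps b\sum_i\frac{\theta_i}{\kappa_i}\re\big(\hat w_i\cdot\overline{\mathrm i\xi\hat u_i}\big).
\]
Since $\eps b|\xi|\le1$, we have $|I|\le C|\hat h|_\cH^2$. We differentiate $I$ by means of \eqref{moments}. When the derivative falls on $\hat u_i$, the result is at most $C\eps^2b|\xi|^2|\hat g|_\cH^2\le C|\hat g|_\cH^2$, because $w=\eps\av{g\chi}$. When it falls on $\hat w_i$, the terms $\kappa_iz_in_iE$ contribute $\sigma b\re(\hat E\cdot\overline{\mathrm i\xi\hat q})=-\sigma b|\hat q|^2\le0$, by Gauss' law. Therefore
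\[
\pt I+b|\xi|^2\sum_i\theta_i|\hat u_i|^2\le C|\hat g|_\cH^2+Cb|\xi||\hat u|\big((1+\eps|\xi|)|\hat g|_\cH+|\hat\cN|_{\cV'}\big).
\]
As $b(1+\eps|\xi|)^2\le2$, Young's inequality gives
\begin{equation}\label{e2}
\pt I+cb|\xi|^2|\hat u|^2\le C|\hat g|_\cV^2+C|\hat\cN|_{\cV'}^2.
\end{equation}
Add a small fixed multiple of \eqref{e2} to \eqref{e1}, and integrate against $(1+|\xi|^2)^2d\xi$. This defines $\cE$ and gives $\cE'+c\cD\le C\|\cN\|_{H^2(\cV')}^2$. By \eqref{Nbound}, the right-hand side is at most $CF^2\|\nabla u\|_{H^1}^2+C\eps^2F^2\cD$. The last term is absorbed by \eqref{small}.
\end{proof}

\begin{lemma}\label{L:gron}
There is $C_1\ge1$, depending only on the model, such that on $[0,T]$
\begin{equation}\label{gron}
Y(t)\le C_1L^2\exp\Big(C_1\int_0^t\omega\|\nabla u\|_{H^1}^2\,d\tau\Big).
\end{equation}
\end{lemma}

\begin{proof}
If $\sigma=0$, then $\cE\le C(\|u\|_{L^2}^2+\cD)\le C(L^{4/5}\cD^{3/5}+\cD)$, by \eqref{nash} and Lemma \ref{L:pos}. So Lemma \ref{L:ode} applies to \eqref{energy} for both values of $\sigma$, and
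\[
\omega\cE(t)+\int_0^t\omega\cD\,d\tau\le CL^2+C\int_0^t\omega\|\nabla u\|_{H^1}^2Y\,d\tau .
\]
It remains to bound $F^2$ by the same quantity. If $\sigma=1$, then $F^2\le C\cE$. If $\sigma=0$, then $1/\omega$ is integrable, and the energy estimate for Maxwell's equations gives
\[
F(t)\le F(0)+C\int_0^t\|j\|_{H^2}\,d\tau\le L+C\Big(\int_0^t\omega\cD\,d\tau\Big)^{1/2}.
\]
Gr\"onwall's lemma now yields \eqref{gron}.
\end{proof}

\section{Error estimates and the dissipation of \texorpdfstring{$\rho$}{rho}}\label{s5}

In this section we assume \eqref{Z}, \eqref{data} and, for some $K\ge L$,
\begin{equation}\label{boot}
Y(t)\le K^2\quad\text{on }[0,T],\qquad \eps K\le c_0 .
\end{equation}
Constants $C_K$ may depend on $K$ and $L$, but not on $T$ or $\eps$. We write $d_i=\rho_i-\rho_i^*$.

Decompose $E=-\nabla\phi+E_T$ with $\dive E_T=0$, and let $A=(-\Delta)^{-1}\curl B$. Then $A\in L^6$, and Faraday's law gives
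\begin{equation}\label{A}
\eps\pt A=-E_T,\qquad \|A\|_{L^\infty}+\|\nabla A\|_{H^1}\le CF .
\end{equation}
The effective density is $\rho_i-\eps\dive W_i$, where
\[
W_i=w_i+\kappa_iz_iu_iA .
\]

\begin{lemma}\label{L:eff}
With $R_i=r_i+\kappa_iz_iA\dive j_i$, we have
\begin{equation}\label{eff}
\pt(\rho_i-\eps\dive W_i)=\kappa_i\dive(\nabla\rho_i+z_i\rho_i\nabla\phi)+\eps\dive R_i .
\end{equation}
Moreover,
\begin{equation}\label{WR}
\|\nabla W\|_{H^1}\le C_K,\qquad \|\nabla W\|_{H^1}^2+\|R\|_{L^2}^2\le C_K\cD .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{A} and the continuity equation, $uE_T=-\eps\pt(uA)-\eps A\dive j$. Thus \eqref{darcy} becomes
\[
j=-\kappa(\nabla\rho+z\rho\nabla\phi)+\kappa znE_T-\eps\pt W-\eps R .
\]
Taking the divergence removes $\kappa znE_T$ and gives \eqref{eff}. Next, $\|w\|_{H^2}$ is bounded both by $C\|h\|_{H^2(\cH)}$ and by $C\eps\|g\|_{H^2(\cH)}$. By \eqref{prod} and \eqref{A}, $\|\nabla(uA)\|_{H^1}\le CF\|\nabla u\|_{H^1}$ and $\|A\dive j\|_{L^2}\le CF\|g\|_{H^1(\cH)}$. Together with \eqref{rbound}, this proves \eqref{WR}.
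\end{proof}

\begin{lemma}\label{L:err}
We have
\begin{equation}\label{errL2}
\sup_{[0,T]}\|d\|_{L^2}^2+\int_0^T\|\nabla d\|_{L^2}^2\,dt\le C_K\eps^2 .
\end{equation}
\end{lemma}

\begin{proof}
Set
\[
\delta_i=d_i-\eps\dive W_i,\qquad \Theta=\sum_iz_i\delta_i,\qquad X=\sum_i\frac{\theta_i}{\kappa_i}\|\delta_i\|_{L^2}^2 .
\]
Then $-\Delta(\phi-\phi^*)=q-q^*=\Theta+\eps\sum_iz_i\dive W_i$. Subtracting \eqref{DD} from \eqref{eff}, we find
\begin{align*}
\pt\delta_i-\kappa_i\Delta\delta_i+\kappa_iz_in_i(q-q^*)
={}&\kappa_iz_i\dive\big(u_i\nabla(\phi-\phi^*)+d_i\nabla\phi^*\big)\\
&+\eps\dive(\kappa_i\nabla\dive W_i+R_i).
\end{align*}
Here $\delta_i\in C([0,T];H^1)$ and $\pt\delta_i\in L^2(0,T;H^{-1})$. We test with $\theta_i\delta_i/\kappa_i$ and sum over $i$. The terms containing $n_i$ add up to $\sigma\int(q-q^*)\Theta\,dx$. By \eqref{WR},
\[
X'+c\|\nabla\delta\|_{L^2}^2+\sigma\|\Theta\|_{L^2}^2\le C\|u\nabla(\phi-\phi^*)\|_{L^2}^2+C\|d\nabla\phi^*\|_{L^2}^2+C_K\eps^2\cD .
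\]
By \eqref{ell}, \eqref{DDbound} and \eqref{WR},
\begin{align*}
\|d\nabla\phi^*\|_{L^2}^2&\le C\|q^*\|_{H^1}^2X+C_K\eps^2\cD,\\
\|u\nabla(\phi-\phi^*)\|_{L^2}^2&\le C\|u\|_{L^3}^2\|\Theta\|_{L^2}^2+C_K\eps^2\cD .
\end{align*}
If $\sigma=0$, then $\|u\|_{L^3}^2\|\Theta\|_{L^2}^2\le CK^2\omega^{-1}X$. If $\sigma=1$, we use $\|u\|_{L^3}^4\le C\|u\|_{L^2}^2\|\nabla u\|_{L^2}^2\le CK^2\cD$ to get
\[
C\|u\|_{L^3}^2\|\Theta\|_{L^2}^2\le\|\Theta\|_{L^2}^2+CK^2\cD X .
\]
In both cases
\begin{equation}\label{X}
X'+c\|\nabla\delta\|_{L^2}^2\le\gamma X+C_K\eps^2\cD,\qquad\text{with }\gamma\ge0,\quad\int_0^T\gamma\,dt\le C_K .
\end{equation}
Since $d(0)=0$, we have $X(0)\le C_K\eps^2$. Gr\"onwall's lemma proves \eqref{errL2} for $\delta$, and \eqref{WR} transfers it to $d$.
\end{proof}

We can now control the integral in \eqref{gron} by that of the limiting solution.

\begin{lemma}\label{L:transfer}
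We have $\displaystyle\int_0^T\omega\|\nabla d\|_{H^1}^2\,dt\le C_K\eps^{1/20}$.
\end{lemma}

\begin{proof}
By \eqref{boot} and \eqref{DDbound},
\begin{equation}\label{crude}
\int_0^T\omega\|\nabla d\|_{L^2}^2\,dt\le\int_0^T\omega\|\Lambda_\eps d\|_{H^2}^2\,dt\le C_K .
\end{equation}
We first show that
\begin{equation}\label{low}
\int_0^T\omega\|\nabla d\|_{L^2}^2\,dt\le C_K\eps^{1/10}.
\end{equation}
For $\sigma=1$ this follows from \eqref{errL2}. For $\sigma=0$, multiply \eqref{X} by $\omega$ and apply Gr\"onwall's lemma, treating $\omega'X$ as a source. Since $X\le C\|d\|_{L^2}^2+C_K\eps^2\cD$, we obtain with \eqref{WR}
\[
\int_0^T\omega\|\nabla d\|_{L^2}^2\,dt\le C_K\eps^2+C_K\int_0^T(1+t)^{1/4}\|d\|_{L^2}^2\,dt .
\]
The times $t\le1/\eps$ contribute at most $C_K\eps^{3/4}$, by \eqref{errL2}. For $t>1/\eps$, we use $\|d\|_{L^1}\le C_L$, Nash's inequality \eqref{nash}, H\"older's inequality and \eqref{crude}. The contribution of these times is at most
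\[
C_K\Big(\int_0^T\omega\|\nabla d\|_{L^2}^2\,dt\Big)^{3/5}\Big(\int_{1/\eps}^\infty(1+t)^{-5/4}dt\Big)^{2/5}\le C_K\eps^{1/10}.
\]
This proves \eqref{low}.

For $\lambda\ge1$, separating the frequencies $|\xi|\le\lambda$ and $|\xi|>\lambda$ gives
\[
\|\nabla d\|_{H^1}^2\le2\lambda^2\|\nabla d\|_{L^2}^2+(\lambda^{-2}+\eps^2)\|\Lambda_\eps d\|_{H^2}^2 .
\]
Choose $\lambda^2=\eps^{-1/20}$ and use \eqref{crude} and \eqref{low}.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{s6}

\subsection{Bootstrap}
With $C_L^*$ from \eqref{DDbound} and $C_1$ from \eqref{gron}, define
\[
K^2=2C_1L^2\exp\big(C_1(2C_L^*+1)\big).
\]
Then choose $\eps_0\in(0,1]$ so that $\eps_0K\le c_0$ and $2C_K\eps_0^{1/20}\le1$, where $C_K$ is the constant of Lemma \ref{L:transfer}. Both numbers depend only on $L$ and the model.

Let $\eps\le\eps_0$. Let $T_*$ be the supremum of the times $T$ such that a solution exists on $[0,T]$ and satisfies $Y\le K^2$ there. Since $Y$ is continuous and $Y(0)\le L^2\le K^2/2$, Lemma \ref{L:loc} gives $T_*>0$. For $T<T_*$, both \eqref{small} and \eqref{boot} hold. Theorem \ref{thmDD} and Lemma \ref{L:transfer} yield
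\[
\int_0^T\omega\|\nabla u\|_{H^1}^2\,dt\le2\int_0^T\omega\big(\|\nabla u^*\|_{H^1}^2+\|\nabla d\|_{H^1}^2\big)dt\le2C_L^*+1 .
\]
By Lemma \ref{L:gron}, $Y\le K^2/2$ on $[0,T_*)$.

Suppose that $T_*<\infty$. Lemma \ref{L:loc} applies at every time before $T_*$, with a lifespan that depends only on $\eps$ and $K$. So the solution extends beyond $T_*$, and by continuity $Y\le K^2$ on a longer interval. This is a contradiction. Hence the solution is global and $Y\le K^2/2$, which implies \eqref{bound}. Lemma \ref{L:pos} gives $f_i\ge0$. Since $\eps F\le c_0$ at all times, local uniqueness applies at every time and gives uniqueness in the class \eqref{space}.

\subsection{Classical regularity}
Assume that the data are smooth in the sense of the theorem. Applying Lemma \ref{L:loc} on consecutive intervals of fixed length, we obtain \eqref{space} with $H^k$ in place of $H^2$, for every $k$. Maxwell's equations then give $(E,B)\in C^1(\R_+;H^k)$.

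Fix $T>0$. We claim that $y=\zeta\partial_x^\alpha h$ belongs to $L^2(0,T;L^2_xH^l_p)$ for all $l\ge1$, all $\alpha$ and all $\zeta\in C_c^\infty(\R^6)$. This is known for $l=1$. If it holds for some $l$, the equation shows that
\[
\pt y-\eps^{-2}\dive_p(D\nabla_py)\in L^2(0,T;L^2_xH^{l-1}_p),\qquad y(0)\in C_c^\infty(\R^6).
\]
On the support of $\zeta$ this is a uniformly parabolic equation in $p$ with smooth coefficients, in which $x$ is a parameter. Standard $L^2$ regularity gives $y\in L^2(0,T;L^2_xH^{l+1}_p)\cap C([0,T];L^2_xH^l_p)$, and the claim follows by induction. Thus all derivatives of $f$ in $(x,p)$ are continuous in $(t,x,p)$. By the equation, so is $\pt f$. \qed

\section{Proof of Theorem \ref{thm2}}\label{s7}

Now \eqref{boot} holds for every $T$, with $K$ determined by $L$. Estimate \eqref{err1} follows from Lemma \ref{L:err} and \eqref{ell}.

To prove \eqref{err2}, let $y=h-u=\eps g$. We test \eqref{weak} with $y$ and use Lemma \ref{L:mom}:
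\[
\frac12\frac d{dt}\|y\|_{L^2(\cH)}^2+\frac c{\eps^2}\|y\|_{L^2(\cV)}^2
\le\frac C\eps\big(\|\nabla_xh\|_{L^2(\cH)}+\|\rho E\|_{L^2}\big)\|y\|_{L^2(\cV)}+\frac{CF}\eps\|y\|_{L^2(\cV)}^2 .
\]
The last term is absorbed by \eqref{small}. With \eqref{bound}, this gives $\frac d{dt}\|y\|_{L^2(\cH)}^2+c\eps^{-2}\|y\|_{L^2(\cH)}^2\le C_L$. Hence $\|y(t)\|_{L^2(\cH)}\le C_L(\eps+e^{-ct/\eps^2})$, with a smaller $c$. Since $f/M-\rho^*=d+y$, we obtain \eqref{err2}.

We turn to the fields. The conductivity $s=\sum_i\kappa_iz_i^2\rho_i^*$ satisfies $0\le s\le C_L$, so \eqref{Ohm} has a unique solution in $C(\R_+;L^2)$. Put
\[
\bar w=\sum_iz_iw_i,\qquad E^\flat=E-E^\circ-\eps\bar w,\qquad B^\flat=B-B^\circ .
\]
Inserting \eqref{darcy} into Amp\`ere's law and subtracting \eqref{Ohm}, we get
\begin{align*}
\pt E^\flat-\eps^{-1}\curl B^\flat+sE^\flat&=-\eps s\bar w-\sum_iz_i(\kappa_iz_id_iE-\kappa_i\nabla d_i-\eps r_i),\\
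\pt B^\flat+\eps^{-1}\curl E^\flat&=-\curl\bar w .
\end{align*}
We have $\|dE\|_{L^2}\le C\|\nabla d\|_{L^2}\|E\|_{L^3}$ and $\|\bar w\|_{H^1}\le C\eps\cD^{1/2}$. By \eqref{err1}, \eqref{rbound} and \eqref{boot}, both right-hand sides are thus bounded by $C_L\eps$ in $L^2(\R_+;L^2)$. The initial value $(-\eps\bar w(0),0)$ is bounded by $C_L\eps$ in $L^2$. Since $s\ge0$, the $L^2$ energy estimate gives $\|(E^\flat,B^\flat)(t)\|_{L^2}\le C_L\eps(1+\sqrt t)$. As $\|\bar w(t)\|_{L^2}\le C_L$, this proves \eqref{err3}.

Finally, suppose that $\rho^*(t_1)\neq\rho^*(t_2)$. Choose $i$ and $\zeta\in C_c^\infty(\R^3)$ with $\int(\rho_i^*(t_2)-\rho_i^*(t_1))\zeta\,dx=1$. The continuity equation and $\av{v_i}=0$ give
\[
\int\big(\rho_i(t_2)-\rho_i(t_1)\big)\zeta\,dx=\frac1\eps\int_{t_1}^{t_2}\!\!\int\Big\langle v_i\Big(\frac{f_i}{M_i}-\rho_i^*\Big)\Big\rangle\cdot\nabla\zeta\,dx\,dt .
\]
By \eqref{err1}, the left-hand side tends to $1$ as $\eps\to0$. The right-hand side is at most
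\[
C\eps^{-1}(t_2-t_1)\|\nabla\zeta\|_{L^2}\sup_{t_1\le t\le t_2}\|f(t)/M-\rho^*(t)\|_{L^2(\cH)} .
\]
This proves \eqref{sharp}. \qed

\begin{thebibliography}{99}

\bibitem{AC} J. A. Alc\'antara and S. Calogero, On a relativistic Fokker--Planck equation in kinetic theory, \emph{Kinet. Relat. Models} \textbf{4} (2011), 401--426.

\bibitem{Ang} S. B. Angenent, Nonlinear analytic semiflows, \emph{Proc. Roy. Soc. Edinburgh Sect. A} \textbf{115} (1990), 91--107.

\bibitem{BHN} P. Biler, W. Hebisch, and T. Nadzieja, The Debye system: existence and large time behavior of solutions, \emph{Nonlinear Anal.} \textbf{23} (1994), 1189--1209.

\bibitem{Bl} A. Blaustein, Diffusive limit of the Vlasov--Poisson--Fokker--Planck model: quantitative and strong convergence results, \emph{SIAM J. Math. Anal.} \textbf{55} (2023).

\bibitem{BG} M. Bostan and T. Goudon, Low field regime for the relativistic Vlasov--Maxwell--Fokker--Planck system; the one and one half dimensional case, \emph{Kinet. Relat. Models} \textbf{1} (2008), 139--170.

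\bibitem{Bou} F. Bouchut, Existence and uniqueness of a global smooth solution for the Vlasov--Poisson--Fokker--Planck system in three dimensions, \emph{J. Funct. Anal.} \textbf{111} (1993), 239--258.

\bibitem{Chae} M. Chae, The global classical solution of the Vlasov--Maxwell--Fokker--Planck system near Maxwellian, \emph{Math. Models Methods Appl. Sci.} \textbf{21} (2011), 1007--1025.

\bibitem{CJ} Y.-P. Choi and J. Jung, Global large smooth solutions and overdamped limits for the damped isothermal Euler--Poisson system, arXiv:2606.04693.

\bibitem{CIL} P. Constantin, M. Ignatova, and F.-N. Lee, Nernst--Planck--Navier--Stokes systems far from equilibrium, \emph{Arch. Ration. Mech. Anal.} \textbf{240} (2021), 1147--1168.

\bibitem{CPSX} T. Crin-Barat, Y.-J. Peng, L.-Y. Shou, and J. Xu, A new characterization of the dissipation structure and the relaxation limit for the compressible Euler--Maxwell system, \emph{J. Funct. Anal.} \textbf{289} (2025), Paper No. 110918.

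\bibitem{DL} R. J. DiPerna and P.-L. Lions, Global weak solutions of Vlasov--Maxwell systems, \emph{Comm. Pure Appl. Math.} \textbf{42} (1989), 729--757.

\bibitem{DMS} J. Dolbeault, C. Mouhot, and C. Schmeiser, Hypocoercivity for linear kinetic equations conserving mass, \emph{Trans. Amer. Math. Soc.} \textbf{367} (2015), 3807--3828.

\bibitem{EG} N. El Ghani, Diffusion limit for the Vlasov--Maxwell--Fokker--Planck system, \emph{IAENG Int. J. Appl. Math.} \textbf{40} (2010).

\bibitem{EM} N. El Ghani and N. Masmoudi, Diffusion limit of the Vlasov--Poisson--Fokker--Planck system, \emph{Commun. Math. Sci.} \textbf{8} (2010), 463--479.

\bibitem{FQ} Z. Fang and K. Qi, Hydrodynamic limit of the Vlasov--Poisson--Fokker--Planck system in low-field regime, arXiv:2512.08346.

\bibitem{Gou} T. Goudon, Hydrodynamic limit for the Vlasov--Poisson--Fokker--Planck system: analysis of the two-dimensional case, \emph{Math. Models Methods Appl. Sci.} \textbf{15} (2005), 737--752.

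\bibitem{HR} M. Herda and L. M. Rodrigues, Large-time behavior of solutions to Vlasov--Poisson--Fokker--Planck equations: from evanescent collisions to diffusive limit, \emph{J. Stat. Phys.} \textbf{170} (2018), 895--931.

\bibitem{LM} J.-L. Lions and E. Magenes, \emph{Non-Homogeneous Boundary Value Problems and Applications}, Vol. I, Springer, 1972.

\bibitem{OAI} OpenAI, Global classical solutions of the three-dimensional relativistic Vlasov--Maxwell system, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{PM} S. Pankavich and N. Michalowski, Global existence for the ``one and one-half'' dimensional relativistic Vlasov--Maxwell--Fokker--Planck system, arXiv:1312.3666.

\bibitem{PS} S. Pankavich and J. Schaeffer, Global classical solutions of the ``one and one-half'' dimensional Vlasov--Maxwell--Fokker--Planck system, \emph{Commun. Math. Sci.} \textbf{14} (2016), 209--232.

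\bibitem{Peng} Y.-J. Peng, Global large smooth solutions for isothermal Euler equations with damping and small parameter, \emph{J. Funct. Anal.} \textbf{287} (2024), Paper No. 110571.

\bibitem{PSX} Y.-J. Peng, L.-Y. Shou, and J. Xu, Global relaxation limit for the one-fluid Euler--Poisson system with large smooth data, arXiv:2606.18015.

\bibitem{PoS} F. Poupaud and J. Soler, Parabolic limit and stability of the Vlasov--Fokker--Planck system, \emph{Math. Models Methods Appl. Sci.} \textbf{10} (2000), 1027--1045.

\bibitem{Sch} S. Schochet, Fast singular limits of hyperbolic PDEs, \emph{J. Differential Equations} \textbf{114} (1994), 476--512.

\bibitem{YY} T. Yang and H. Yu, Global classical solutions for the Vlasov--Maxwell--Fokker--Planck system, \emph{SIAM J. Math. Anal.} \textbf{42} (2010), 459--488.

\bibitem{Zh} M. Zhong, Diffusion limit and the optimal convergence rate of the Vlasov--Poisson--Fokker--Planck system, arXiv:2208.03746.

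\end{thebibliography}
\end{document}
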